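\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\red}{\mathrm{red}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Unirationality of $\A^1$-connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed
field $k$. One calls $X$ universally $R$-trivial, or
$\A^1$-connected, if over every extension $F$ of $k$, any two
$F$-points of $X$ are joined by a chain of rational curves defined
over $F$. Retract rational varieties have this property, and Asok and
Morel raised the question of the converse. The converse would force
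every $\A^1$-connected smooth projective variety to be unirational.
We prove this consequence in dimension at most three, in any
characteristic. It follows that a smooth projective reduction of a
retract rational threefold is unirational. In higher dimension we
prove unirationality when the chains can be moved into any dense open
set. In characteristic zero, we reduce the general case to a density
statement for rational points.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a variety over an algebraically closed field $k$, and let
$F$ be an extension of $k$. By a \emph{link} from $x \in X(F)$ to
$y \in X(F)$ we mean a rational map
$c: \Pro^1_F \dashrightarrow X_F$, defined at $0$ and $1$, with
$c(0)=x$ and $c(1)=y$. Two points are $R$-equivalent if a chain of
links joins them. The variety $X$ is \emph{universally $R$-trivial}
if $X(F)$ is a single $R$-equivalence class for every $F$. For smooth
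projective varieties, this is the same as connectedness in the sense
of $\A^1$-homotopy theory (see \cite[Corollary 2.4.4]{AM} and
\cite[Theorem 8.5.1]{KS}).

A smooth projective variety which is retract rational, that is, a
rational retract of a projective space, is universally $R$-trivial
\cite{AM}, \cite{KS}. Whether the converse holds is an open question
(see \cite[Remark 2.3.11]{AM} and \cite[Remark 2.4]{Saw}). The two
properties are known to be equivalent for tori, by work of
Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and for semisimple simply
connected groups, by a recent theorem of Sawant \cite{Saw}. These
results hold over arbitrary fields, but they concern varieties which
are unirational to begin with.

For a general $X$ there is a prior question: must a universally
$R$-trivial smooth projective variety be unirational? The hypothesis
provides rational curves over function fields, and no evident maps
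from affine spaces of higher dimension. Smoothness is needed. For
example, the projective cone over a curve of positive genus is not
unirational, although each of its points is joined to the vertex by a
line. Nor can $R$-equivalence be replaced by rational equivalence of
zero-cycles, since Barlow surfaces are universally $CH_0$-trivial and
of general type (see the discussion in \cite[Section 1]{FL}).

Our main result answers this question for threefolds.

\begin{thm} \label{t.main}
Let $X$ be a smooth projective variety of dimension at most $3$ over
an algebraically closed field of any characteristic. If $X$ is
universally $R$-trivial, then $X$ is unirational.
\end{thm}

Universal $R$-triviality passes from the geometric generic fiber of a
smooth projective family to the special fiber. This is due to
Colliot-Th\'el\`ene; see \cite[Proposition 2.19]{FL}. We therefore
obtain the following, which includes the case of mixed
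characteristic.

\begin{cor} \label{c.reduction}
Let $\mathcal X$ be a smooth projective family of threefolds over a
discrete valuation ring with algebraically closed residue field. If
the geometric generic fiber is retract rational (for instance,
rational or stably rational), then the special fiber is unirational.
\end{cor}

The proof gives two further results, valid in every dimension.

\begin{thm} \label{t.open}
Let $X$ be a variety over an algebraically closed field $k$, and let
$K = k(X)$. Suppose that for every dense open $U \subset X$, the
generic point is $R$-equivalent in $U(K)$ to a point of $U(k)$. Then
$X$ is unirational.
\end{thm}

This applies whenever the two generic points of $X$ over
$k(X \times X)$ are joined by a single link, since we may specialize
the second point to a general point of $U(k)$.

\begin{thm} \label{t.general}
Let $X$ be a universally $R$-trivial smooth projective variety of
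dimension $n$ over an algebraically closed field $k$ of characteristic
$0$. If $X$ is not unirational, then a smooth projective model of $X$
has a surjective morphism to a variety $B$, with generic fiber $Y$,
such that:
\begin{enumerate}
\item $Y$ is geometrically unirational and $2 \le \dim Y \le n-2$;
\item for some finitely generated extension $L$ of $k(B)$, the set
$Y(L)$ is nonempty but not Zariski dense in $Y_L$.
\end{enumerate}
\end{thm}

Sawant proves his theorem by lifting torsors on the projective line,
which requires a group structure. We instead form the quotient of $X$
by its largest family of unirational subvarieties. We then show that
a link which moves the generic point of the quotient must avoid a
fixed dense open subset of $X$. The construction imitates the
rationally connected quotient of Campana \cite{Cam} and
Koll\'ar--Miyaoka--Mori \cite{KMM}, with the composition of sprays,
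an idea of Gromov \cite{Gro}, in place of chains of curves. When the
fibers are curves, the last step is a form of Enriques' criterion for
the unirationality of a conic bundle. The closest predecessor of
Theorem \ref{t.open} that we know is the work of Ionescu and Naie
\cite{IN}, who deduce unirationality or rationality from uniqueness
properties of quasi-lines.

We emphasize that we do not prove retract rationality, so the question
of Asok and Morel remains open. In dimension at least $4$ we do not
prove unirationality in general either. In characteristic $0$, Theorem
\ref{t.general} gives it for varieties with no fibration as in (1),
such as birationally rigid Fano varieties. It would give it for all
$X$ if one knew that a smooth projective geometrically unirational
variety with a rational point has a dense set of rational points.

\medskip

{\em Conventions:} Varieties over $k$ are integral. The letters
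$x,y,z$ applied to points of $k$-varieties denote closed points from
now on. We write $F^{\perf}$ for the perfect closure of a field $F$.
If $k$ has characteristic $p>0$, then $Z^{(e)}$ is the variety with the
same underlying space as $Z$ and structure sheaf
${\mathcal O}_Z^{1/p^e}$. In characteristic $0$ we put $Z^{(e)} = Z$.
A \emph{perfect map} $Z \dashrightarrow X$ is a point of
$X(k(Z)^{\perf})$, that is, a rational map
$Z^{(e)} \dashrightarrow X$ for some $e$. It defines a continuous map
with constructible image on a dense open subset of $Z$. Perfect maps
can be restricted and composed in the same way as rational maps, and
in characteristic $0$ they are just rational maps. Since
$(\A^m)^{(e)} \simeq \A^m$, the target of a dominant perfect map from
$\A^m$ is unirational. Unirational parametrizations are not required
to be separable.

\section{$R$-equivalence and unirational families} \label{s.prelim}
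In this section we recall how $R$-equivalence behaves under blowing
up. We then introduce unirational families, show that there is a
largest one, and construct the quotient by it. Our main reference
for rational curves is \cite{Kol}.

The first lemma is well known (cf.~\cite[Proposition 10]{CTS}).

\begin{lemma} \label{l.blowup}
Let $X$ be a universally $R$-trivial smooth projective variety, and
let $\pi: X \dashrightarrow B$ be a rational map to a projective
variety. Assume that $k$ has characteristic $0$ or that
$\dim X \le 3$. Then there is a birational morphism $X' \to X$, with
$X'$ smooth, projective and universally $R$-trivial, such that $\pi$
extends to a morphism $X' \to B$.
\end{lemma}

\begin{proof}
The base ideal of $\pi$ can be made principal by a sequence of
blow-ups with smooth centers, by \cite{Hir} in characteristic $0$ and
by \cite[Proposition 4.4]{CP} in dimension at most $3$. So it suffices
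to show that one such blow-up $X' \to X$ preserves universal
$R$-triviality.

The fiber over any field-valued point of $X$ is a projective space,
possibly of dimension $0$. Hence a link over $F$, viewed as a point of
$X(F(t))$, lifts to $X'(F(t))$. The lift is a morphism
$\Pro^1_F \to X'_F$ because $X'$ is proper. Two $F$-points in the same
fiber are $R$-equivalent, so chains of links can be lifted with
prescribed endpoints.
\end{proof}

We will use the following observation twice.

\begin{lemma} \label{l.irreducible}
Let $f: Z \to T$ be a flat morphism of schemes of finite type over
$k$. Suppose that $T$ and all closed fibers of $f$ are irreducible.
Then $Z$ is irreducible, and the preimage of a dense subset of $T$ is
dense in $Z$.
\end{lemma}

\begin{proof}
The map $f$ is open, which gives the second assertion. The images of
two nonempty open subsets of $Z$ have a closed point in common. The
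two subsets then meet in the fiber over that point, since the fiber is
irreducible.
\end{proof}

For the rest of this section, $X$ is any projective variety. A closed
subvariety $W \subset X \times X$ is a \emph{unirational family} if it
contains the diagonal and is the closure of the image of
$$
X \times \A^m \dashrightarrow X \times X, \qquad
(x,u) \mapsto (x,s(x,u)),
$$
for some perfect map $s: X \times \A^m \dashrightarrow X$. We say that
$s$ parametrizes $W$. The diagonal is an example, with $m=0$. Since
$W$ contains the diagonal, $s$ is dominant. We write
$$
W_x = \{ y : (x,y) \in W \},
$$
so that $x \in W_x$.

\begin{lemma} \label{l.good}
Let $W$ be a unirational family parametrized by $s$. There is a dense
open $U \subset X$ over which the first projection $W \to X$ is flat,
such that for every $x \in U$ the restriction $s(x,\cdot)$ is defined
and is a dominant perfect map $\A^m \dashrightarrow W_x$. In
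particular, the sets $W_x$ for $x \in U$ are irreducible and all have
the same dimension.
\end{lemma}

\begin{proof}
Let $D \subset X \times \A^m$ be a dense open set on which $s$ is
defined, and let $r = \dim W - \dim X$. The image of $D$ in $W$
contains a dense open set $W^\circ$. Choose $U$ inside the projection
of $D$ to $X$, so that over $U$ the variety $W$ is flat and the fibers
of $W \setminus W^\circ$ have dimension less than $r$.

For $x \in U$ the fiber $W_x$ has pure dimension $r$, so $W^\circ_x$
is dense in it. Since $W^\circ_x \subset s(D_x) \subset W_x$, the
lemma follows.
\end{proof}

\begin{lemma} \label{l.compose}
Let $W_1$ and $W_2$ be unirational families, and let $U$ be an open
set as in Lemma \ref{l.good} for $W_2$. There is a unirational family
$W$ containing $W_1$ and $W_2$, such that $(W_2)_y \subset W_x$
whenever $(x,y) \in W_1$ and $y \in U$.
\end{lemma}

\begin{proof}
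Let $s_i$ parametrize $W_i$. Put $T = W_1 \cap (X \times U)$, a dense
open subset of $W_1$, and let
$$
P = \{ (x,y,z) : (x,y) \in T, \ (y,z) \in W_2 \}.
$$
The projection $P \to T$ is a base change of $W_2|_U \to U$. By Lemma
\ref{l.irreducible}, $P$ is irreducible.

Since $s_1$ is dominant, we have a perfect map
$$
(x,u,v) \mapsto \bigl(x,\ s_1(x,u),\ s_2(s_1(x,u),v)\bigr)
$$
to $P$. By Lemma \ref{l.good}, the closure of its image contains the
fibers of $P$ over a dense subset of $T$. Hence this map is dominant.

Let $W$ be the closure of the image of $P$ under
$(x,y,z) \mapsto (x,z)$. The points of $P$ with $z=y$ show that
$W \supset W_1$, and those with $y=x$ show that $W \supset W_2$. Thus
$W$ is a unirational family, parametrized by $s_2(s_1(x,u),v)$. The
last assertion follows from the definition of $P$.
\end{proof}

By Lemma \ref{l.compose}, a unirational family of maximal dimension
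contains every other one. We call it the \emph{largest} unirational
family on $X$.

\begin{prop} \label{p.quotient}
Let $W$ be the largest unirational family on $X$. There are a dense
open $U \subset X$ as in Lemma \ref{l.good}, a projective variety
$B$, and a flat morphism $\pi: U \to B$, such that
$$
\pi^{-1}(\pi(x)) = W_x \cap U \qquad \mbox{for all } x \in U.
$$
These properties persist if $U$ is replaced by a dense open subset.
\end{prop}

\begin{proof}
Start with $U$ as in Lemma \ref{l.good}, and apply Lemma
\ref{l.compose} with $W_1 = W_2 = W$. By maximality, the resulting
family is $W$ again. Thus if $x,y \in U$ and $y \in W_x$, then
$W_y \subset W_x$. Both sets are irreducible of the same dimension, so
they are equal. Since $y \in W_y$, we conclude that for $x,y \in U$,
\begin{equation} \label{e.classes}
y \in W_x \iff W_y = W_x.
\end{equation}

Give the preimage of $W$ in $U^{(e)} \times X$ its reduced structure.
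For large $e$, its generic fiber over $U^{(e)}$ is geometrically
reduced. After shrinking $U$, we may therefore assume that it is flat
over $U^{(e)}$ with reduced closed fibers. It then defines a morphism
$h$ from $U^{(e)}$ to a component of the Hilbert scheme of $X$, and
$h(x) = h(y)$ if and only if $W_x = W_y$.

Embed this component in a projective space. In characteristic $p$,
compose $h$ with the map raising the coordinates to the power $p^e$.
That map is bijective on points, and the composite descends to $U$.
In either characteristic we obtain a morphism $\pi$ on $U$ with the
same fibers as $h$. Let $B$ be the closure of its image, and shrink
$U$ so that $\pi$ is flat. By \eqref{e.classes}, the fibers of $\pi$
are as claimed. The last assertion is clear.
\end{proof}

\begin{cor} \label{c.point}
If $B$ is a point, then $X$ is unirational.
\end{cor}

\begin{proof}
In this case $W_x = X$ for $x \in U$, so Lemma \ref{l.good} gives a
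dominant perfect map $\A^m \dashrightarrow X$.
\end{proof}

\section{Curves in the quotient}
This section contains the lemma through which we use the maximality
of $W$. We keep the notation $X$, $W$, $U$, $\pi$, $B$ of Proposition
\ref{p.quotient}, and let $s$ parametrize $W$. Let
$\Gamma \subset X \times B$ be the closure of the graph of $\pi$.

\begin{lemma} \label{l.key}
Let $c: X \times \A^1 \dashrightarrow U$ be a perfect map, and let
$V \subset X \times B$ be the closure of the image of
$(x,t) \mapsto (x,\pi(c(x,t)))$. If $V$ contains $\Gamma$, then
$V = \Gamma$.
\end{lemma}

\begin{proof}
The set $B^\circ = \pi(U)$ is open in $B$. Put
$T = V \cap (X \times B^\circ)$, a dense open subset of $V$, and let
$$
Q = \{ (x,z) \in X \times U : (x,\pi(z)) \in T \}.
$$
The map $Q \to T$ is a base change of $U \to B^\circ$, so it is flat
with irreducible closed fibers. Hence $Q$ is irreducible. It contains
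the diagonal of $U$, because $V \supset \Gamma$.

We claim that the closure $\overline Q \subset X \times X$ is a
unirational family. Let $(x,t)$ be a point where $c$ is defined, and
put $y = c(x,t) \in U$. By Lemma \ref{l.good}, $s$ is defined at
$(y,u)$ for general $u$. Therefore
$$
(x,t,u) \mapsto \bigl(x,\ s(c(x,t),u)\bigr)
$$
is a perfect map. For fixed $(x,t)$, its values are dense in
$\{x\} \times W_y$, which is the closure of the fiber of $Q$ over
$(x,\pi(y))$. These points $(x,\pi(y))$ are dense in $T$. By Lemma
\ref{l.irreducible}, the closure of the image is $\overline Q$. This
proves the claim.

Since $W$ is the largest unirational family, $Q \subset W$. Now let
$(x,b) \in T$ with $x \in U$, and choose $z \in U$ with $\pi(z)=b$.
Then $(x,z) \in Q$, so $z \in W_x$, and hence $b = \pi(x)$. Thus a
dense open subset of $V$ lies in $\Gamma$.
\end{proof}

Let $K = k(X)$, let $\eta \in U(K)$ be the generic point, and put
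$\xi = \pi(\eta) \in B(K)$. We identify a morphism
$\beta: \Pro^1_K \to B_K$ with the corresponding point of $B(K(t))$.

\begin{cor} \label{c.constant}
Let $\beta: \Pro^1_K \to B_K$ be a morphism with $\beta(0) = \xi$. If
$\beta$ lifts to a point of $U(K(t)^{\perf})$, then $\beta$ is
constant.
\end{cor}

\begin{proof}
The lift is a perfect map $c: X \times \A^1 \dashrightarrow U$. The
generic fiber of the associated variety $V \to X$ is the image of
$\beta$ in $B_K$. It contains $\xi$, which is the generic point of
$\Gamma$. By Lemma \ref{l.key} we have $V = \Gamma$, so the image of
$\beta$ is the point $\xi$.
\end{proof}

\begin{remark}
The lift need not pass through $\eta$, and the map $c$ need not be
dominant. This will allow us to replace a link by any other lift of
its image in $B$.
\end{remark}

\section{Proof of Theorem \ref{t.main}}
We keep the notation of the previous section. We first treat the case
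in which the links stay in $U$.

\begin{proof}[Proof of Theorem \ref{t.open}]
The hypothesis and the conclusion are birational, so we may assume
that $X$ is projective. Choose a chain of links in $U_K$ from $\eta$
to a point $x_0 \in U(k)$. If a link $c$ of this chain satisfies
$\pi(c(0)) = \xi$, then $\pi \circ c$ is constant by Corollary
\ref{c.constant}, so $\pi(c(1)) = \xi$. By induction,
$\xi = \pi(x_0)$. Thus the generic point of $B$ is a $k$-point, and
$X$ is unirational by Corollary \ref{c.point}.
\end{proof}

We prove Theorems \ref{t.main} and \ref{t.general} together. Let $X$
be smooth, projective and universally $R$-trivial, and assume that $k$
has characteristic $0$ or that $\dim X \le 3$. Suppose that $X$ is not
unirational. Then $\dim B > 0$ by Corollary \ref{c.point}.

Choose $X' \to X$ as in Lemma \ref{l.blowup}, and write $\pi$ also for
the morphism $X' \to B$. After shrinking $U$, we may regard it as an
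open subset of $X'$. Let $E = k(B)$, and let $Y$ be the generic fiber
of $X' \to B$. It is an integral regular projective scheme over $E$
with function field $K$. Put $Y^\circ = Y \cap U$.

By Proposition \ref{p.quotient}, the sets $W \cap (U \times U)$ and
$U \times_B U$ coincide. Taking fibers over $\eta$, we see that
$s(\eta,\cdot)$ parametrizes a dense subset of $Y^\circ \times_E K$.
Hence $Y$ is geometrically irreducible, and its reduced geometric
fiber is unirational.

\begin{prop} \label{p.points}
Let $L = K(t)^{\perf}$. There is a nonconstant morphism
$\beta: \Pro^1_K \to B_K$ which induces an embedding $E \subset L$,
such that $Y(L)$ is nonempty and $Y^\circ(L)$ is empty.
\end{prop}

\begin{proof}
Since $X'$ is universally $R$-trivial, there is a chain of links over
$K$ from $\eta$ to a point of $X'(k)$. The image of that point in $B$
differs from $\xi$, because $\dim B > 0$. So some link is not
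contracted by $\pi$. Let $c$ be the first such link, and put
$\beta = \pi \circ c$. Then $\beta$ is nonconstant and
$\beta(0) = \xi$.

Since $\xi$ lies over the generic point of $B$, so does the point
$\beta \in B(K(t))$. This gives embeddings
$E \subset K(t) \subset L$, and $c$ is a point of $Y(L)$. A point of
$Y^\circ(L)$ would be a lift of $\beta$ to $U(L)$, which is impossible
by Corollary \ref{c.constant}.
\end{proof}

We claim that
\begin{equation} \label{e.fiber}
\dim Y \ge 2.
\end{equation}
If $\dim Y = 0$, then $Y = Y^\circ$, contradicting Proposition
\ref{p.points}. Suppose that $\dim Y = 1$, and let $\widetilde Y$ be
the normalization of $(Y \times_E E^{\perf})_{\red}$. It is a smooth
projective geometrically integral curve over $E^{\perf}$. It is
geometrically unirational, so it has genus $0$.

The curve $Y$ is normal, and $\widetilde Y$ is its normalization in a
purely inseparable extension of its function field. Hence
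$\widetilde Y \to Y$ is radicial and surjective. As $L$ is perfect, it
follows that $\widetilde Y(L) = Y(L)$, which is nonempty. Therefore
$\widetilde Y_L \simeq \Pro^1_L$. All but finitely many of its
$L$-points lie over $Y^\circ$, again contradicting Proposition
\ref{p.points}. This proves \eqref{e.fiber}.

Next we claim that
\begin{equation} \label{e.base}
\dim B \ge 2.
\end{equation}
Suppose that $B$ is a curve. It is rational, since $\beta$ is
nonconstant, so $E \simeq k(t)$. It suffices to find a point of
$Y^\circ(E^{\perf})$. Indeed, such a point is a perfect map
$\gamma: \A^1 \dashrightarrow U$ with $\pi \circ \gamma$ dominant. For
$c(x,t) = \gamma(t)$, the variety $V$ of Lemma \ref{l.key} is then
$X \times B$. This contains $\Gamma$ strictly, contradicting that
lemma.

We use the following theorem. A smooth projective separably rationally
connected variety over the function field of a curve over $k$ has a
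Zariski dense set of rational points. Existence of a point is proved in
\cite{GHS} in characteristic $0$ and in \cite{dJS} in general, and
density then follows from \cite[Theorem IV.6.10]{Kol}. In
characteristic $0$ the theorem applies to $Y$, which is smooth and
geometrically unirational, and gives the required point.

In characteristic $p$ we have $\dim X \le 3$, so $Y$ is a surface by
\eqref{e.fiber}. Let $\widetilde Y$ be a projective resolution of the
surface $(Y \times_E E^{\perf})_{\red}$. It is smooth and
geometrically integral over $E^{\perf}$. Let $S$ be its base change to
an algebraic closure of $E$. We know that $S$ is unirational, and we
now show that it is rational.

Let $\sigma$ be the first nonconstant link in a chain in $X'_K$ from
$\eta$ to a $k$-point. Then $\sigma(0) = \eta$, so the generic point of
$\Pro^1_K$ is mapped into $U$. By Corollary \ref{c.constant},
$\pi \circ \sigma$ is constant with value $\xi$. Thus $\sigma$ is a
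nonconstant morphism $\Pro^1_K \to Y_K$ which sends $0$ to the generic
point of $Y$. Extend scalars from $K$ to the function field of $S$,
lift to the resolution, and spread out. We obtain a dense open
$S^\circ \subset S$ and a morphism
$$
\phi: S^\circ \times \Pro^1 \to S, \qquad \phi(y,0) = y,
$$
such that each $\phi_y = \phi(y,\cdot)$ is nonconstant.

Differentiating with respect to $y$ gives global sections of
$\phi_y^* T_S$ which span its fiber at $0$. So $\phi_y^* T_S$ has no
summand of negative degree, that is, $\phi_y$ is a free rational
curve. Hence all plurigenera of $S$ vanish
\cite[IV.1.9, IV.1.11]{Kol}, and $S$ is birationally ruled
\cite{Mum}. The base of the ruling is rational because $S$ is
unirational. Thus $S$ is rational, and in particular separably
rationally connected.

The surface $\widetilde Y$ and its morphism to $Y$ are defined over
$E^{1/p^e}$ for some $e$, and this field is the function field of a
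curve over $k$. By the theorem quoted above, $\widetilde Y$ has a
rational point lying over $Y^\circ$. This proves \eqref{e.base}.

By \eqref{e.fiber} and \eqref{e.base}, $\dim X \ge 4$, which proves
Theorem \ref{t.main}. In characteristic $0$, the same inequalities
give part (1) of Theorem \ref{t.general}, and Proposition
\ref{p.points} gives part (2), with $L = K(t)$. \qed

\begin{example}
Consider again the projective cone $X$ over a smooth curve $C$ of
positive genus, mentioned in the introduction. Its only rational
curves are the rulings. So for general $x$, the set $W_x$ is the
ruling through $x$, and we may take $\pi$ to be the projection to $C$.
The generic point $\eta$ is joined to a general point $x_0 \in X(k)$
by two links. Both are contracted by $\pi$, and yet
$\pi(\eta) \ne \pi(x_0)$, because the links meet at the vertex, where
$\pi$ is undefined. Blowing up the vertex makes $\pi$ a morphism, but
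the exceptional curve is a copy of $C$, and the chain does not lift.
Thus it is Lemma \ref{l.blowup} that fails for this singular variety.
\end{example}

\end{document}
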